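\documentclass{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}{Question}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BC{\mathbb C}
\def\BP{\mathbb P}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cK{\mathcal K}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cT{\mathcal T}
\def\fc{\mathfrak c}
\def\fn{\mathfrak n}
\def\Mb{\overline{M}}
\def\vir{\mathrm{vir}}
\def\ev{\mathrm{ev}}
\def\ch{\operatorname{ch}}
\def\Td{\operatorname{Td}}
\def\vol{\operatorname{vol}}
\def\Aut{\operatorname{Aut}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Gevrey series in quantum $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quantum $K$-theory of every smooth complex projective
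variety converges. The descendant potentials of all genera converge on one
domain, and there the genus expansion is Gevrey. We also show that the
generating series of the descendants at a marked point is a nicely bounded
polynomial divided by a $q$-factorial. For a Fano manifold, a sharper form of
the denominator implies that the regularized quantum period has integer
coefficients, and that the quantum differential equation is solved by
$E$-functions. The method resembles the one that Garoufalidis and L\^e used for the
LMO invariant: a Gromov norm, exponential estimates for local pieces, and a
count of graphs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Gevrey series}

A series $\phi=\sum_a\phi_az^a$ with coefficients in a normed algebra is
\emph{Gevrey} when $\|\phi_a\|\le C^{a+1}a!$ for some $C$. We put
\begin{equation}
\label{eq.norm}
|\phi|=\sum_a\frac{\|\phi_a\|}{a!},
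\end{equation}
and in two variables we divide the coefficient of $z^aw^b$ by $a!\,b!$. This
norm is submultiplicative, and $\phi$ is Gevrey iff $\phi(\varepsilon z)$ has
finite norm for some $\varepsilon>0$. The example to keep in mind is the
divergent Stirling series $\sum_{a\ge1}B_{a+1}z^a/(a(a+1))$.

Garoufalidis and L\^e \cite{GL} found two ways to prove that a series is
Gevrey when no differential equation for it is known. The first is to put an
$l^1$-norm, the \emph{Gromov norm}, on the space where a universal invariant
lives. Each local piece is then bounded exponentially, and all factorial
growth comes from gluing graphs. The second is to express the series through
the $q$-factorials $(q)_n=(1-q)\cdots(1-q^n)$ and a \emph{nicely bounded}
sequence $f_n\in\BZ[q^{\pm1}]$. This means that the exponents in $f_n$ are
$O(n^2)$, and that the sum $\|f_n\|_1$ of the absolute values of its
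coefficients is at most $C^n$. We carry both definitions from knots and 3-manifolds
to the counting of curves.

\subsection{Formal power series in quantum $K$-theory}

Let $X\subset\BP^r$ be a smooth connected complex projective variety of
dimension $x\ge1$, with hyperplane class $h$. Let $M=\Mb_{g,n}(X,\beta)$ be
the space of stable maps, with evaluation map $\ev:M\to X^n$, cotangent lines
$L_i$ and $\psi_i=c_1(L_i)$. We measure its size by
$$
d=h\cdot\beta,\qquad N=2g-2+n+3d .
$$
If $M$ is not empty, then $N\ge1$ and $g,n,d\le3N$. Givental \cite{Gi1} and
Lee \cite{Le} defined the invariants
$$
\la E_1L^{a_1},\dots,E_nL^{a_n}\ra_{g,\beta}
=\chi\Big(X^n,\ (E_1\boxtimes\dots\boxtimes E_n)\otimes
\ev_*\big(\cO^{\vir}_M\otimes L_1^{a_1}\cdots L_n^{a_n}\big)\Big).
$$
Here $a_i\in\BZ$, and the $E_i$ lie in the topological $K$-group
$K^0(X)\otimes\BC$. For integral classes $E_i$ the invariants are integers.
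The genus $g$ \emph{potential} is the formal series
$$
F_g=\sum_{n,\beta}\frac{Q^\beta}{n!}\la t,\dots,t\ra_{g,\beta},
\qquad t=\sum_{a\in\BZ}t_aL^a .
$$
The pairing and the product of the \emph{big quantum $K$-ring} are given by
the second and third derivatives of $F_0+\frac12\chi(X,t_0\otimes t_0)$ at
$t=t_0$.

Do these series converge? Iritani, Milanov and Tonita \cite{IMT} proved that
the big quantum $K$-ring converges for certain targets, including projective
spaces and the flag manifold $Fl_3$, by reconstructing it from a
$q$-difference equation. The small quantum $K$-ring of $G/P$ is polynomial in
$Q$; see \cite{ACT}. We know of no result for general $X$.

In cohomology the same question goes back to \cite{KM}, and a precise estimate
was conjectured by Zinger \cite{Zi}. Convergence has been established for
several classes of targets in \cite{Ir1,Zi,CI,Ir2,LLYZ}. McLean \cite{Mc}
bounded the primary genus zero invariants of every $X$, by comparing $X$ with
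the ambient projective space, but his bound does not give convergence.

$K$-theory presents a further difficulty. The Riemann--Roch theorem of
\cite{GT,Gi2} expresses its invariants through cohomological ones, but by
means of divergent series of Stirling type. There is one such series for each
root of unity $\zeta$, and it involves the small denominator $1-\zeta$.

\subsection{Quantum $K$-theory converges}

Fix an algebra norm on $H^*(X;\BC)$ and put $\|E\|=\|\ch E\|$. From now on,
$C$ is a constant that depends only on $X\subset\BP^r$ and on this norm. Its
value may grow from line to line.

\begin{theorem}
\label{thm.bound}
For all $g,n,\beta$, all classes $E_i$ and all integers $a_i$ we have
$$
\big|\la E_1L^{a_1},\dots,E_nL^{a_n}\ra_{g,\beta}\big|
\le C^N\,(2g)!\,n!\,\prod_{i=1}^n\|E_i\|\,e^{2\sqrt{|a_i|}} .
$$
\end{theorem}

\begin{theorem}
\label{thm.conv}
There is $\varepsilon>0$ such that all the potentials $F_g$ converge
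absolutely on the domain
$$
|Q^\beta|\le\varepsilon^{h\cdot\beta}\ \text{ for all effective }\beta,\qquad
\sum_a\|t_a\|\,e^{2\sqrt{|a|}}\le\varepsilon ,
$$
and satisfy $|F_g|\le C^{g+1}(2g)!$ there. In particular, the big quantum
$K$-ring of $X$ converges, and $\sum_gF_g\lambda^{2g}$ is a Gevrey series in
$\lambda$.
\end{theorem}

\subsection{Nicely bounded polynomials}

The descendants at one marked point are collected in the series
$$
R(q)=\sum_{a\ge0}q^a\la E_1L^a,E_2,\dots,E_n\ra_{g,\beta}.
$$

\begin{theorem}
\label{thm.nice}
There is an integer $c$, depending only on $X\subset\BP^r$, such that for
integral classes $E_i$
$$
R(q)=\frac{f(q)}{(q)_{cN}},\qquad f\in\BZ[q],\quad \deg f<\deg\,(q)_{cN},
\quad \|f\|_1\le C^N(2g)!\,n!\prod_i\|E_i\| .
$$
\end{theorem}

Thus, for fixed $g$ and fixed $E_1,\dots,E_n$, the numerators are nicely
bounded as the degree grows. The coefficients of the $K$-theoretic
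$J$-function are series of this kind. It follows that the $J$-function
converges for every $q$ with $|q|\ne1$, on a domain that does not depend on
$q$.

\subsection{Arithmetic Gevrey series from Fano manifolds}

When $X$ is Fano we can control the denominator of $R(q)$ more closely, and
this has consequences for the cohomological invariants
$\la\tau_a\gamma,\dots\ra_{0,\beta}$. A series $\sum_\nu c_\nu t^\nu/\nu!$
with rational coefficients is an \emph{$E$-function} if it satisfies a linear
differential equation over $\BQ[t]$, and both $|c_\nu|$ and the common
denominator of $c_0,\dots,c_\nu$ grow at most exponentially. These are the
holonomic arithmetic Gevrey series of order $-1$ of \cite{An}.

\begin{theorem}
\label{thm.fano}
Let $X$ be Fano, and write $\nu=c_1(X)\cdot\beta$.
\begin{itemize}
\item[(a)] If $\nu\ge2$, then $\nu!\,\la\tau_{\nu-2}\,\mathrm{pt}\ra_{0,\beta}$
is an integer. Hence the regularized quantum period of $X$ has integer
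coefficients.
\item[(b)] For all $\gamma,\gamma'\in H^*(X;\BQ)$, the series
$\sum_{\beta\ne0}\sum_a\la\tau_a\gamma,\gamma'\ra_{0,\beta}\,t^{\nu}$ is an
$E$-function.
\end{itemize}
\end{theorem}

The series in (b) make up the fundamental solution of the quantum differential
equation. Both statements are predicted by mirror symmetry; see \cite{CCGGK}.
Integrality of the period follows from \cite{Tk,Ma,Jo} when $X$ has a suitable
Lagrangian torus or anticanonical divisor. Our proof needs neither. It uses
the limit $q\to1$ that was studied in \cite{GT,MR}.

\subsection{What next?}

\begin{question}
Is the Borel transform of $\sum_gF_g\lambda^{2g}$ resurgent?
\end{question}

\begin{question}
For which $X$ are the polynomials of Theorem \ref{thm.nice} $q$-holonomic in
$\beta$?
\end{question}

\begin{question}
Our proof relies on the positivity of algebraic cycles. Does Theorem
\ref{thm.bound} hold for closed symplectic manifolds?
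\end{question}

\subsection{Plan of the proof}

In Section \ref{sec.norms} we adapt the Gromov norm to algebraic cycles, and
we collect the local estimates and the graph counts. From \cite{GL} we take
the definitions, but none of the theorems.

Section \ref{sec.vir} contains the cohomological input, a bound for the Gromov
norm of the virtual class with tautological insertions. We mark hyperplane
sections as in \cite{FuP}, and then argue as in the refined B\'ezout theorem
of \cite{Fu}.

In Section \ref{sec.K} we write a $K$-theoretic invariant as a sum over graphs
and bound it, uniformly in the orders of all the automorphisms that occur. The
decomposition into graphs is due to Givental and Tonita \cite{GT,Gi2}. Gevrey
estimates were used earlier by Iritani \cite{Ir1} to control the Stirling
series in the quantum Lefschetz theorem.

Theorems \ref{thm.nice} and \ref{thm.fano} are deduced in Sections
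\ref{sec.nice} and \ref{sec.fano}.

\section{Norms, majorants and graphs}
\label{sec.norms}

In Sections \ref{sec.norms} and \ref{sec.vir}, (co)homology has real
coefficients, and is taken on proper Deligne--Mumford stacks with projective
coarse spaces. Degrees are complex degrees.

\subsection{The Gromov norm}

Let $h_i$ be the class $h$ on the $i$th factor of $X^n$. For $u\in H_*(X^n)$
put $\vol(u)=\int_ue^{h_1+\dots+h_n}$.

\begin{definition}
The \emph{Gromov norm} $|u|$ of an algebraic class $u\in H_*(X^n)$ is the
infimum of $\sum_j|c_j|\vol(Z_j)$ over all presentations $u=\sum_jc_j[Z_j]$ by
subvarieties.
\end{definition}

This is the norm of \cite{GL} for the spanning set $\{[Z]/\vol(Z)\}$. We will
estimate it by majorants. A homology class is \emph{pseudoeffective} if it is
a limit of classes of effective real cycles.

\begin{definition}
For homology classes, $u\prec v$ means that $v+u$ and $v-u$ are
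pseudoeffective. For cohomology classes on $Y$, $\Phi\prec\Psi$ means that
$\Phi\cap[Z]\prec\Psi\cap[Z]$ on every smooth projective variety $Z$ with a
morphism to $Y$.
\end{definition}

\begin{lemma}
\label{lem.major}
\begin{itemize}
\item[(a)] The relation $\Phi\prec\Psi$ is preserved by sums, products,
pull-backs, and push-forward along a family of curves. Together with
$u\prec v$, it implies $\Phi\cap u\prec\Psi\cap v$. A nef divisor class
$\alpha$ satisfies $\alpha\prec\alpha$.
\item[(b)] Let $Z$ be integral. If $\alpha_i,\alpha_i'$ are nef and
$(\alpha_i'-\alpha_i)\cap[Z]$ is pseudoeffective, then
$\prod\alpha_i\cap[Z]\prec\prod\alpha'_i\cap[Z]$.
\item[(c)] If $E$ is an effective Cartier divisor on $Z$, and $\alpha$ and
$\alpha-E$ are nef, then $(\alpha-E)^a\cap[E]\prec\alpha^{a+1}\cap[Z]$.
\item[(d)] A fixed algebraic vector bundle $F$ on $X$ satisfies
$\ch_b(F)\prec Ch^b$.
\item[(e)] If $u\prec v$ on $X^n$, then $|u|\le\vol(v)$. Moreover
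$|\int_u\gamma_1\times\dots\times\gamma_n|\le C^n|u|\prod\|\gamma_i\|$ for all
$\gamma_i\in H^*(X;\BC)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Every integral closed substack is a generically finite image of a smooth
projective variety, and nef classes are limits of ample ones. For products,
use
$$
2(\Psi\Psi'\pm\Phi\Phi')=(\Psi+\Phi)(\Psi'\pm\Phi')+(\Psi-\Phi)(\Psi'\mp\Phi').
$$

(b) Replace one factor at a time.

(c) We have
$\alpha^{a+1}-E(\alpha-E)^a=\alpha(\alpha^a-(\alpha-E)^a)+(\alpha-E)^{a+1}$.
Now use (b).

(d) For suitable $k,k',s$, the bundle $F(k)$ is globally generated and is a
subbundle of $\cO(k')^s$. The quotient $F'$ is globally generated too. Chern
classes of such bundles preserve effectivity, and $c(F(k))c(F')=(1+k'h)^s$. So
$c_b(F(k))\prec Ch^b$. Finally, $\ch_b(F)$ is a polynomial in these classes
and $h$.

(e) Write $2u=(v+u)-(v-u)$. For the second claim, represent the $\gamma_i$ by
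harmonic forms. By Wirtinger's theorem, $\vol(Z)$ is the Riemannian volume of
$Z$.
\end{proof}

\subsection{Counting graphs}

A \emph{flag} of a graph is a half-edge or a leg.

\begin{lemma}
\label{lem.ribbon}
There are at most $6^F(4g-1)!!$ connected ribbon graphs of genus $g$ with $F$
flags.
\end{lemma}

\begin{proof}
Choose a spanning tree, and $2g$ more edges that form with it a graph with one
face. The other edges are noncrossing chords in this face. Walk around the
tree and give each flag one of six letters. Four letters record the first or
second end of a tree edge or of a chord, the ends of a chord being ordered
along the face. The other two record a leg, or an end of one of the $2g$
edges. The resulting word, and the pairing of these last $4g$ ends, determine
the graph.
\end{proof}

Let $\kappa_i$ be the push-forward of $\psi_{m+1}^{i+1}$ to $\Mb_{g,m}$.

\begin{lemma}
\label{lem.psi}
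$\displaystyle\int_{\Mb_{g,m}}\prod_j\psi_j^{b_j}\,
\exp\Big(\sum_{i\ge1}(i+1)!\,\kappa_i\Big)
\le\frac{C^{g+m}(2g)!\,m!}{\prod_jb_j!}$.
\end{lemma}

\begin{proof}
Kontsevich's identity \cite[\S3]{Ko}, with all its variables equal to $1$,
reads
$$
\sum_{b}\prod_j(2b_j-1)!!\int_{\Mb_{g,m}}\prod_j\psi_j^{b_j}
=\sum_\Gamma\frac{2^{-\#\text{vertices}}}{|\Aut\Gamma|}\qquad(m\ge1).
$$
Here $\Gamma$ runs over the trivalent ribbon graphs of genus $g$ with $m$
numbered faces. Since $(4g-1)!!\le4^g(2g)!$, Lemma \ref{lem.ribbon} gives the
claim when there are no $\kappa$ classes. (A sharper bound is in \cite{Ag}.)

The $\psi$ classes are nef, and they increase by effective divisors when a
point is added \cite{ACG}. So an integral does not decrease if we replace
$\kappa_{i_1}\cdots\kappa_{i_l}$ by $\prod_j\psi_{m+j}^{i_j+1}$ on
$\Mb_{g,m+l}$. The factors $(i_j+1)!$ then cancel. We have
$(m+l)!/l!\le2^{m+l}m!$ and $l\le3g+m$, and at most $2^{3g+m}$ sequences
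$(i_1,\dots,i_l)$ contribute.
\end{proof}

A \emph{weighted graph} is a connected graph with $n$ numbered legs, and
possibly some unnumbered legs of two kinds. A vertex $v$ has valence $n_v$,
and carries a genus $g_v$, an effective class $\beta_v$ and an integer
$k_v\ge1$. We require $N_v=2g_v-2+n_v+3h\cdot\beta_v\ge1$. The \emph{genus} of
the graph is $b_1+\sum g_v$, where $b_1$ is its first Betti number. Its
\emph{size} is $\sum k_vN_v$.

\begin{lemma}
\label{lem.graphs}
Summing over the weighted graphs of genus at most $g$ and size at most $S$, we
have
$$
\sum_\Gamma\frac1{|\Aut\Gamma|}\prod_v(2g_v)!\,n_v!\le C^S(2g)!\,n! .
$$
\end{lemma}

\begin{proof}
The factor $\prod n_v!$ counts the linear orders of the flags at the vertices.
Such orders amount to a ribbon structure, of genus at most $b_1/2$, and a
first flag at each vertex. There are at most $3S$ flags. By Lemma
\ref{lem.ribbon}, there are at most $C^S(2b_1)!\,n!$ ordered graphs with given
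$b_1$.

The numbers $k_vN_v$ can be chosen in at most $2^S$ ways. The number of
effective classes of a given degree grows polynomially, so the number of
choices of $(g_v,\beta_v,k_v)$ is polynomial in $k_vN_v$. Finally,
$(2b_1)!\prod(2g_v)!\le(2g)!$.
\end{proof}

\subsection{Nef classes}

Let $\pi:\cC\to Y$, $f:\cC\to X$ be a family of stable maps. Let $D$ be the
sum of the marked sections, and put
$$
A=c_1(\omega_\pi(D)),\qquad \ell=f^*h .
$$
The class $A$ vanishes along the marked sections and along the nodes. If the
pointed curves themselves are stable, then $A$ and all $\psi$ classes are nef
\cite{ACG}.

\begin{lemma}
\label{lem.nef}
\begin{itemize}
\item[(a)] The classes $\psi_i+2h_i$ and $A+2\ell$ are nef.
\item[(b)] Suppose that the pointed curves are stable. Then $3A-D$ is nef. So
is $6A-E$, where $E$ is the exceptional divisor of the blow-up of $\cC$ along
the nodes.
\item[(c)] Let $k\ge0$, and let $P'$ be a set of marked sections with
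$kd+|P'|>0$. Then $R^1\pi_*(f^*\cO(-k)(-P'))$ is a vector bundle with nef
dual.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $Y$ is a smooth projective curve, over which the
components, nodes and branches of the generic fibre are defined. Let $S$ be
the normalization of a component of $\cC$. We count the preimages of the
generic nodes among its marked sections. Let $T$ be a section of $S$, and let
$\alpha$ be nef of degree $e\ge1$ on the fibres. The Hodge index theorem gives
$(\alpha-eT)^2\le0$. With adjunction on the minimal resolution of $S$, we get
\begin{equation}
\label{eq.hodge}
-\omega_{S/Y}\cdot T+\sum\frac{pp'}{p+p'}=T^2\le2\,\alpha\cdot T .
\end{equation}
The sum is over the nodes $uv=t^{p+p'}$ that $T$ passes through, where $p$ and
$p'$ are the orders of $u$ and $v$ on $T$.

(a) Let $T$ be the $i$th marked section. If $f$ contracts the fibres of $S$,
they are stable pointed curves, and $\psi_i$ is nef. Otherwise take
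$\alpha=\ell$ in \eqref{eq.hodge}. The class $A+2\ell$ is
$\psi_{n+1}+2h_{n+1}$ on the space with one more marked point.

(b) On curves in $D$ or in $E$, the claims follow from the nefness of the
cotangent lines at the marked points and at the branches of the nodes. For any
other section $T$, take $\alpha=A$. If $D_S$ is the marked divisor of $S$, we
obtain
$$
D_S\cdot T+\sum\frac{pp'}{p+p'}\le3A\cdot T .
$$
Now use $D\cdot T\le D_S\cdot T$ and $E\cdot T\le D_S\cdot T+\sum\min(p,p')$.

(c) The line bundle has no sections on the fibres. So we get a vector bundle,
with dual $\pi_*(\omega_\pi(P')\otimes\Lambda)$, where $\Lambda=f^*\cO(k)$.
Residues along $P'$ and along the generic nodes give an exact sequence
$$
0\to\bigoplus_S\pi_*(\omega_{S/Y}\otimes\Lambda)\to
\pi_*(\omega_\pi(P')\otimes\Lambda)\to\bigoplus_T\Lambda|_T\to
\bigoplus_SR^1\pi_*(\omega_{S/Y}\otimes\Lambda).
$$
In the last term, only those $S$ contribute on whose fibres $\Lambda$ has
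degree $0$. On a connected union of such $S$, the bundle $\Lambda$ comes from
one nef line bundle on $Y$, and the last map is given by a constant matrix. So
its kernel is a sum of nef line bundles.

By Fujita's theorem \cite{Fj}, the direct image of the relative canonical
bundle of a fibred surface is nef. Apply this to a resolution of $S$ if
$\Lambda$ has degree $0$ on its fibres. Otherwise apply it to the double cover
of the resolution branched along a general member of $|\Lambda^2|$. Thus the
first term is nef,and extensions of nef bundles are nef.
\end{proof}

\subsection{A majorant for Riemann--Roch}

We recall the formula of Chiodo \cite{Ch} and Tseng \cite{Ts}, which for $k=1$
is that of Mumford and Faber--Pandharipande \cite{FaP}. Let $\rho$ be an
admissible $\BZ/k$-cover of $\cC$, let $\Lambda$ be an eigensheaf of
$\rho_*\cO$, and let $V=f^*F\otimes\omega_\pi(D)^s$. Then
\begin{equation}
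\label{eq.rr}
\begin{aligned}
\ch R\pi_*(V\otimes\Lambda)={}&\pi_*\Big(\ch V\,\frac{A}{e^A-1}\Big)
-\sum_i\ch V|_{p_i}\sum_{a\ge0}\frac{B_{a+1}(\theta_i)}{(a+1)!}\psi_i^a\\
&+\frac12\iota_*\Big(\ch V\sum_{a\ge1}\frac{B_{a+1}(\theta)}{(a+1)!}\,
\eta_a\Big),\qquad
\eta_a=\frac{\psi_+^a-(-\psi_-)^a}{\psi_++\psi_-}.
\end{aligned}
\end{equation}
Here $p_i$ are the marked sections, and $\iota_*$ is the Gysin map from the
space of fibres with a node and an order of its branches. The numbers
$\theta_i,\theta\in[0,1)$ are determined by the monodromy, and vanish if
$k=1$. Note that $|B_a(\theta)|\le C^aa!$.

Our universal majorant is the class
$$
\cK=\exp\Big(\sum_{a+b\ge2}a!\;\pi_*\big((A+4\ell)^a\ell^b\big)\Big).
$$
Write $\cK(t)$ for $\cK$ with its degree $i$ part multiplied by $t^i$. Then
$\cK^2\prec\cK(2)$.

\begin{proposition}
\label{prop.rr}
Fix a vector bundle $F$ on $X$. If the pointed curves are stable and $P'$ is
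any set of marked sections, then $c\big(R\pi_*(f^*F(-P'))\big)^{\pm1}\prec\cK(C)$.
\end{proposition}

\begin{proof}
We have $c=\exp\sum_i(-1)^{i-1}(i-1)!\ch_i$ and $\ell^{x+1}=0$. So it suffices
to show that
$$
\ch_i\prec C^i\sum_{a+b=i+1}\pi_*(A^a\ell^b)\qquad(i\ge1).
$$
Use \eqref{eq.rr} with $k=1$. The twist by $P'$ only changes the coefficients
of the terms $\psi_i^0$. By Lemma \ref{lem.major}(d), we may replace
$\ch_b(F)$ by $\ell^b$, and this settles the first term. Now let the base be
smooth and connected. Lemma \ref{lem.major}(c) with $\alpha=3A$ gives
$\sum_i\psi_i^a\cap[p_i]\prec(3A)^{a+1}\cap[\cC]$, which settles the second.

In the third term only odd $a$ occur. Near a node $\cC$ has equation $uv=t$,
and the scheme $\cN$ of nodes is $u=v=0$. It is the disjoint union of a part
$\cN_1$, where $t$ vanishes identically, and a part $\cN_2$ that is regularly
embedded in codimension $2$. By the excess intersection formula,
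$\frac12\iota_*\eta_a$ is the push-forward of
$$
\eta_a\cap[\cN_2]-(\psi_+^a+\psi_-^a)\cap[\cN_1]
\ \prec\
\sum_{i+j=a-1}\psi_+^i\psi_-^j\cap[\cN_2]+(\psi_+^a+\psi_-^a)\cap[\cN_1].
$$
The right side is the codimension $a+1$ part of the Segre class of $\cN$ in
$\cC$. So it is the push-forward of $(-E)^a\cap[E]=(6A-E)^a\cap[E]$. By Lemma
\ref{lem.major}(c), it is majorized by $(6A)^{a+1}\cap[\cC]$.
\end{proof}

\subsection{Segre classes}

Let $F$ be a vector bundle on $Y$ with nef dual. Let $p:\BP(F\oplus\cO)\to Y$
be its projective completion. The class $\xi_F=c_1(\cO(1))$ is nef. For an
effective cycle $Z$ on the total space of $F$, put
$$
s(Z)=\sum_jp_*(\xi_F^j\cap[\overline Z]).
$$
This class is pseudoeffective. The intersection of $Z$ with the zero section
is a graded piece of $c(F)\cap s(Z)$. If $Z$ is a cone, then
$s(Z\times_YF')=c(F')^{-1}\cap s(Z)$. See \cite[\S3.3, \S4.1]{Fu}.

\begin{lemma}
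\label{lem.segre}
Let $\varphi:F\to F'$ be a linear map of bundles with nef duals, and let
$Z\subset F$ be a closed substack of pure dimension.
\begin{itemize}
\item[(a)] If $Z$ is integral, then $\xi_F-\xi_{F'}$ is effective on the
closure of the graph of $\varphi|_Z$, and $s(\overline{\varphi(Z)})\prec s(Z)$.
\item[(b)] The normal cone $\fn\subset F\oplus F'$ of $Z\cap\ker\varphi$ in
$Z$ satisfies $s(\fn)\prec s(Z)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The map $\varphi\oplus1$ sends one tautological line into the other. Let
the general fibre of $\varphi|_Z$ have dimension $e$. Its closure has positive
integer degree, so Lemma \ref{lem.major}(b), applied to $\xi_F^e\xi_{F'}^j$
and $\xi_F^{e+j}$, gives the inequality.

(b) The cone is the limit, as $t\to\infty$, of the graph of $t\varphi|_Z$
\cite[Remark 5.1.1]{Fu}. So $\overline Z$ is rationally equivalent to
$\overline\fn$ plus an effective cycle.
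\end{proof}

\section{The Gromov norm of the virtual class is Gevrey}
\label{sec.vir}

In this section we prove the following estimate.

\begin{proposition}
\label{prop.vir}
If $\Phi\prec\cK$ on $M=\Mb_{g,n}(X,\beta)$, then
$$
\Big|\ev_*\Big(\Phi\prod_i\psi_i^{a_i}\cap[M]^{\vir}\Big)\Big|
\le\frac{C^N(2g)!\,n!}{\prod_ia_i!}.
$$
\end{proposition}

The virtual dimension is at most $CN$, so we may assume that $\sum a_i\le CN$.
We suppose that $d>0$ until the last step.

The virtual class is defined by embedding the intrinsic normal cone of $M$,
relative to the stack of prestable curves, into $h^1/h^0(R\pi_*f^*T_X)$
\cite{BF,Be}. Thanks to positivity, we will need to describe this cone only on
an open set that meets all of its components.

\subsection{A chart}

Let $X$ be cut out, as a scheme, by forms of degree $\delta$. Fix
$R>\max(2r,\delta)$. Call a stable map \emph{transverse} to hyperplanes
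$H_0,\dots,H_R$ if their preimages consist of $(R+1)d$ distinct smooth
unmarked points. The cones of all the spaces $M$ have countably many components
in total. So we can fix hyperplanes in general position, transverse to $X$,
such that the support of every component contains a transverse map.

Let $U$ be the stack of transverse maps with an ordering of each $f^{-1}(H_i)$.
It is finite \'etale of degree $d!^{R+1}$ over an open substack of $M$. It is
also locally closed in $\Mb_{g,m}(X,\beta)$, where $m=n+(R+1)d$. Let $P$ be the
set of marked points that come from $H_0$, and $P'$ the set of all the others.

On $B=\Mb_{g,m}$ consider the bundles
$$
V=\pi_*\big(\cO(P)|_{P+P'}\big)^{\oplus r}
=\Big(\bigoplus_{p\in P}L_p^{-1}\oplus\bigoplus_{p\in P'}\cO\Big)^{\oplus r},
\qquad G=R^1\pi_*\cO(-P')^{\oplus r}.
$$
Both have nef duals. Let $\partial:V\to G$ be the connecting homomorphism. A
point of $V$ prescribes principal parts at $P$ and values at $P'$ for $r$
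sections of $\cO(P)$. Over any base, such sections exist iff the point lies in
$\ker\partial$, and then they are unique.

Identify $\BP^r\setminus H_0$ with $\BC^r$. Define $\cA\subset V$ by the
following conditions:
\begin{itemize}
\item each principal part lies in the punctured affine cone over $X\cap H_0$;
\item each value lies in $X\setminus H_0$, and also in $H_i$ if the point
comes from $H_i$.
\end{itemize}
Then $\cA$ is smooth over $B$. Let $Y$ be the reduced closure of $U$ in
$\Mb_{g,m}(X,\beta)\times_B\BP(V\oplus\cO)$, and let $\mu:Y\to M$ be the
forgetful map.

\begin{lemma}
\label{lem.chart}
\begin{itemize}
\item[(a)] $U$ is an open substack of $\cA\cap\ker\partial$. In particular,
$\dim Y\le CN$.
\item[(b)] The closure of $\cA$ in $V$ has Segre class
$s(\cA)=(\deg X)^m\prod_{p\in P}(1-\psi_p)^{-x}\cap[B]$.
\item[(c)] The $m$-pointed curves over $Y$ are stable.
\end{itemize}
\end{lemma}

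\begin{proof}
(a) Over $\cA\cap\ker\partial$, the $r$ sections define a map $f$ to $\BP^r$
with $f^*H_0=P$. Restrict to the open set where every $f^{-1}(H_i)$ is finite
on the fibres. Comparing degrees, $f^*H_i$ is then the $i$th group of marked
points. So $f^*\cO(\delta)(-P')$ has negative degree, and nonpositive degree
on each component. It has no sections, and therefore $f$ factors through $X$.
This open set is $U$.

(b) The fibres of $\cA$ are products of $m$ varieties of degree $\deg X$.
Project each factor generically to a linear space of its own dimension. This
gives a finite map of degree $(\deg X)^m$ from the projective closure of $\cA$
onto $\BP(V_0\oplus\cO)$. Here $V_0$ is the sum of
$\bigoplus_{p\in P}(L_p^{-1})^{\oplus x}$ and a trivial bundle.

(c) Suppose that a component of a fibre is not contracted and has at most two
special points. Its image meets every $H_i$. An isolated intersection at a
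nonspecial point would deform to an unmarked intersection point over $U$, and
there are none. So every $H_i$ passes through one of two points. This
contradicts $R>2r$.
\end{proof}

\subsection{Comparing two cones}

The constant vector fields on $\BC^r$ trivialize $T_{\BP^r}(-\log H_0)(-H_0)$.
So $\cT=T_X(-\log H_0)(-H_0)$ is a subbundle of $\cO_X^r$. The quotient is
$N_{X/\BP^r}(-1)$, which embeds in a sum of copies of $\cO(\delta-1)$. Fix
sums $W,W'$ of negative powers of $\cO(1)$, with surjections
$$
W\to T_X,\qquad W'\to W\times_{T_X}\cT .
$$
By Lemma \ref{lem.nef}(c), the bundles
$$
F=R^1\pi_*f^*W,\qquad F'=R^1\pi_*(f^*W'(-P'))
$$
on $Y$ have nef duals. There are linear maps $\varphi:F'\to F$ and
$\varphi':F'\to G$, defined on all of $Y$.

The bundle $F$ comes from $M$, where it is the degree $1$ term of a two-term
resolution of $R\pi_*f^*T_X$. It contains the cone of \cite{BF}. Let
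$\fc\subset F$ be the closure over $Y$ of the pull-back of this cone to $U$.
By our choice of hyperplanes,
\begin{equation}
\label{eq.piece}
d!^{R+1}[M]^{\vir}\ \text{ is a graded piece of }\ \mu_*\big(c(F)\cap s(\fc)\big).
\end{equation}
Let $\fn\subset G$ be the closure over $Y$ of the normal cone of $U$ in $\cA$.
We regard $\fc$ and $\fn$ as cycles.

\begin{lemma}
\label{lem.cones}
$s(\fc)\prec c(F')^{-1}\cap s(\fn)$.
\end{lemma}

\begin{proof}
The stack $\cA$ is smooth over the stack of $n$-pointed prestable curves. So,
over $U$, both cones are smooth with connected fibres over the intrinsic
normal cone. Their components $\fc_j$ and $\fn_j$ therefore correspond, with
equal multiplicities. Over a point $u=(\Sigma,f)$ of $U$, the fibre of $\fc_j$
is the preimage in $F_u$ of the image of $\fn_j$ in $H^1(\Sigma,f^*T_X)$.

For a bundle $\mathcal V$ on $X$, write
$H[\mathcal V]=H^1(\Sigma,f^*\mathcal V(-P'))$. A point $y$ of $\fn$ over $u$
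is represented by a map to $U$ from an Artinian scheme, together with an
extension to $\cA$ over a small thickening. This extension prescribes a curve,
principal parts and values. Locally on the curve, the map to $X$ extends with
the prescribed data, and the local extensions form a torsor under
$f^*\cT(-P')$. Let $o\in H[\cT]$ be its class.

Up to signs, which do not matter for cones, $o$ has the following images. In
$H[\cO^r]=G_u$ it maps to $y$, by the definition of $\partial$. In
$H^1(\Sigma,f^*T_X)$ it maps to the obstruction to extending $f$, which is the
image of $y$ \cite[\S4]{BF}. Moreover $H[\cT]\to G_u$ is injective, because
$f^*\cO(\delta-1)(-P')$ has no sections.

The space $F'_u$ surjects onto the fibre product of $F_u$ and $H[\cT]$ over
$H^1(\Sigma,f^*T_X)$. Indeed, given a pair $(e,o)$ in it, lift $e$ to $H[W]$.
Correct the lift by an element of $f^*W|_{P'}$, so that it agrees with $o$ in
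$H[T_X]$. Then use the right exactness of $H^1$.

It follows that, over $U$, the map $\varphi$ sends the locus
$\{(y,e')\in\fn_j\times_YF':y=\varphi'(e')\}$ onto $\fc_j$. Hence some
component of the normal cone of this locus in $\fn_j\times_YF'$ dominates
$\fc_j$ under a linear map. Both parts of Lemma \ref{lem.segre} now give
$s(\fc_j)\prec s(\fn_j\times_YF')$.
\end{proof}

\subsection{Proof of Proposition \ref{prop.vir}}

By Lemma \ref{lem.nef}(a), $\psi_i=(\psi_i+2h_i)-2h_i\prec\psi_i+4h_i$. By
Lemma \ref{lem.chart}(c) and Proposition \ref{prop.rr}, the classes $c(F)$ and
$c(F')^{-1}$ are majorized by $\cK(C)$ on $Y$. Combine this with
\eqref{eq.piece}, Lemma \ref{lem.cones} and Lemma \ref{lem.major}(e). Since
$\dim Y\le CN$, the norm that we want is at most
\begin{equation}
\label{eq.main}
\frac{C^N}{d!^{R+1}}\int_{s(\fn)}\cK\cdot
\mu^*\Big(\cK\prod_{i=1}^n(\psi_i+4h_i)^{a_i}e^{h_i}\Big).
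\end{equation}

The integral is a positive combination of intersection numbers of nef classes.
They are taken on fibre powers of $\cC$ over the projective completions of the
$\fn_j$. By flatness, every irreducible component of these spaces meets the
locus over $U$. Lemma \ref{lem.major}(b) therefore shows that the following
three steps do not decrease the integral.
\begin{itemize}
\item Drop $\mu^*$. Indeed, adding points increases $\psi_i$ and $A$ by
effective divisors, and these contain no component of a curve over $U$.
\item Expand the powers of $\psi_i+4h_i$ and $A+4\ell$, and discard the
multiples of $h_i^{x+1}$ and $\ell^{x+1}$.
\item Replace $\ell$ by $\xi+3A$ and $h_i$ by $\xi$, where $\xi=\xi_V$.
\end{itemize}
To justify the last step, note that over $Y$ the tautological line lies in
$\ker\partial\oplus\cO$. So it defines a map $\cO(-\xi-P)\to\cO^{r+1}$ on
$\cC$. Over $U$ this is an isomorphism onto $f^*\cO(-1)$, hence it factors
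through $f^*\cO(-1)$ everywhere. Thus $\xi+P-\ell$ and $\xi-h_i$ are
effective. Also, $3A-P=(3A-D)+P'$ is pseudoeffective.

The integrand is now a polynomial with positive coefficients in $\xi$ and the
$\psi$ and $\kappa$ classes of $B$. At $\xi=1$ it is bounded, coefficient by
coefficient, by
$$
C^N\sum_{a_i-x\le b_i\le a_i}\ \prod_{i=1}^n\psi_i^{b_i}\,
\exp\Big(\sum_{i\ge0}C^{i+1}(i+1)!\,\kappa_i\Big),
\qquad\kappa_0=2g-2+m\le CN .
$$
For a monomial $\alpha$ in the $\psi$ and $\kappa$ classes, and any $j$, we
have
$$
\int_{s(\fn)}\xi^j\alpha\le\int_{s(\cA)}\alpha .
$$
To see this, view the normal cone inside $V\oplus G$ over $B$. Lemma
\ref{lem.segre}(a) lets us replace both $\xi_V$ and $\xi_G$ by
$\xi_{V\oplus G}$, and then Lemma \ref{lem.segre}(b) applies.

The coefficients of $s(\cA)$ in Lemma \ref{lem.chart}(b), in degrees up to
$\dim B$, add up to at most $C^N$. Also $a_i!/b_i!\le a_i^x\le C^{a_i}$ for
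$a_i\ge1$. By Lemma \ref{lem.psi}, the quantity \eqref{eq.main} is at most
$$
\frac{C^N(2g)!\,m!}{d!^{R+1}\prod_ia_i!}.
$$
Since $m!\le(R+2)^m\,n!\,d!^{R+1}$, this proves the proposition for $d>0$.

If $d=0$, then $M=\Mb_{g,n}\times X$, and $[M]^{\vir}$ is a graded piece of
$c(T_X)\,c(R\pi_*f^*T_X)^{-1}\cap[M]$. The classes $\ell$ and $h_i$ come from
the factor $X$. So Lemma \ref{lem.major}(d) and Proposition \ref{prop.rr}
reduce the estimate directly to Lemma \ref{lem.psi}. \qed

\section{Quantum $K$-theory is Gevrey}
\label{sec.K}

\subsection{The Kawasaki formula}

Let $I$ be the inertia stack of $M$. Its points are stable maps $(\Sigma,f)$
with an automorphism $\sigma$. Its obstruction theory is the
$\sigma$-invariant part of that of $M$. Let $\Td_\sigma$ be the multiplicative
class whose value on a line bundle, with first Chern class $u$ and
$\sigma$-eigenvalue $\zeta$, is
\begin{equation}
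\label{eq.td}
\frac{u}{1-e^{-u}}\quad\text{if }\zeta=1,\qquad
\frac1{1-\zeta^{-1}e^{-u}}\quad\text{if }\zeta\ne1 .
\end{equation}
Let $T^{\vir}$ be the virtual tangent bundle of $M$, and $\zeta_i$ the
eigenvalue of $\sigma$ on $L_i$. We use the virtual Kawasaki--Riemann--Roch
theorem \cite{To,RS} for the map $\ev$. It says that for $E\in K^0(X^n)$,
\begin{equation}
\label{eq.kaw}
\chi\Big(X^n,E\otimes\ev_*\big(\cO^{\vir}\otimes\textstyle\prod_iL_i^{a_i}\big)\Big)
=\displaystyle\int_{[I]^{\vir}}\Td_\sigma(T^{\vir})\,\ev^*\ch E\,
\prod_i\zeta_i^{a_i}e^{a_i\psi_i}.
\end{equation}
For $\zeta=(\zeta_1,\dots,\zeta_n)$, let $I_\zeta$ be the corresponding open
and closed part of $I$. Let $m_i$ be the order of $\zeta_i$, and put
$$
J_{\zeta,b}=\int_{[I_\zeta]^{\vir}}\Td_\sigma(T^{\vir})
\prod_i\ev_i^*(\gamma_i)\,\psi_i^{b_i}.
$$

\begin{proposition}
\label{prop.inertia}
There is an integer $c$, depending only on $X\subset\BP^r$, such that
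$J_{\zeta,b}=0$ unless $m_i(b_i+1)\le cN$ for all $i$. Moreover,
$$
\sum_\zeta|J_{\zeta,b}|\prod_im_i^{b_i}\le
C^N(2g)!\,n!\prod_i\frac{\|\gamma_i\|}{b_i!}.
$$
\end{proposition}

The idea is as follows. A piece of the curve on which $\sigma$ has order $k$
has a quotient of size $O(N/k)$. Each unit of that size will cost at most
$C^k$.

\subsection{Cutting a curve with an automorphism}
\label{sub.cut}

We follow \cite{GT,Gi2}. Call a node of $\Sigma$ \emph{balanced} if its
stabilizer in $\la\sigma\ra$ fixes its smoothing parameter. Equivariant
deformations can smooth exactly these nodes. Normalize $\Sigma$ at the other
nodes. Let $\Sigma_v$ be the $\sigma$-orbits of connected components of the
result, and let $k_v$ be the order of $\sigma$ on $\Sigma_v$. A power of
$\sigma$ that is trivial on one branch of a balanced node is trivial on the
other. So $\BZ/k_v$ acts freely on a dense open subset of $\Sigma_v$.

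If the stabilizer of a balanced node exchanges its branches, then it has order
$2$. We insert a rational component at each such node; it carries two smooth
fixed points. Then we mark the following orbits of smooth points. They become
the flags of a weighted graph $\Gamma$ with vertices $v$.
\begin{itemize}
\item The original marked points are the numbered legs.
\item An orbit of unbalanced nodes gives an edge if its branches form two
orbits. It gives a \emph{folded leg} if they form one.
\item Every other orbit with nontrivial stabilizer gives a \emph{branch leg}.
\end{itemize}
Now $\Sigma_v$ is an admissible $\BZ/k_v$-cover, possibly disconnected, of a
stable map in $\Mb_{g_v,n_v}(X,\beta_v)$. The genus of $\Gamma$ is that of
$\Sigma/\sigma$, so it is at most $g$. We claim that
\begin{equation}
\label{eq.size}
\sum_vk_vN_v\le86N .
\end{equation}
Indeed, $N$ is the degree of $A+3\ell$ on $\Sigma$. By the Riemann--Hurwitz
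formula, its degree on $\Sigma_v$ is $k_v\chi_v>0$. Here
$\chi_v=N_v-\sum1/e$, where $e$ runs over the orders of the stabilizers at the
branch legs. Hurwitz's classical argument gives $\chi_v\ge1/42$. Also
$\chi_v\ge N_v-n_v/2\ge N_v/2-1$. Hence $N_v\le2\chi_v+2\le86\chi_v$.

To reverse the construction, consider the Artin stack of admissible
$\BZ/k$-covers of $n$-pointed prestable curves of genus $g$, with a chosen
point over each marked point. It is smooth. It is proper, flat and
quasi-finite over the stack of prestable curves, with at most $k^{2g+2n}$
points in a general fibre; see \cite{ACV}. So it has at most $k^{2g+2n}$
connected components $\tau$, each of degree at most $k^{2g+2n}$. Let $M^\tau$
be the base change of $\tau$ to $\Mb_{g,n}(X,\beta)$, with the pulled-back
virtual class.

Take points of the spaces $M^{\tau_v}$ whose evaluations match along the edges
of $\Gamma$. At an edge, glue the two chosen points and their translates. At a
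folded leg with orbit of size $2j$, glue each point to its image under
$\sigma^j$. Then forget the branch legs and contract the inserted components.
Whether this gives a point of $I$ with graph $\Gamma$ depends only on the
$\tau_v$. We obtain
\begin{equation}
\label{eq.glue}
[I]^{\vir}=\sum_\Gamma\frac1{|\Aut\Gamma|}\sum_{(\tau_v)}c_\tau\,
\mathrm{gl}_*\Delta^!\prod_v[M^{\tau_v}]^{\vir},\qquad0\le c_\tau\le1 .
\end{equation}
Here $\Delta$ is the product of the diagonals of $X$ over the edges. The
number $c_\tau$ is $0$ if the gluing is not allowed, and otherwise $1/c_\tau$
is the number of ways to choose the points.

To prove \eqref{eq.glue}, note that on both sides the relative obstruction
theory is $R\pi_*f^*T_X$ on the quotient curve. The gluing map is the base
change of the gluing map between smooth Artin stacks of curves, in which only
the degrees of $f$ on the components are remembered. That map is proper. Its
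degree is found at a general point, where all nodes are unbalanced. There the
fibre consists of an identification of the graph with $\Gamma$ and a choice of
points. By Costello's formula \cite{Co,HW}, virtual classes push forward with
this same degree.

\subsection{The weights of edges and legs}
\label{sub.edges}

Pull $T^{\vir}$ back to a term of \eqref{eq.glue}, and use the normalization
sequence. A vertex contributes
$$
T_v=R\pi_*\Big(\rho_*\cO\otimes\big(f^*T_X-\omega_\pi(D)^{-1}\big)\Big)
+\sum_{\text{balanced nodes}}(\cO(\delta)-\cO).
$$
Here $\pi$ is the quotient curve, $\rho$ is the cover, and $\delta$ is the
local boundary divisor along which the node persists. An unbalanced node
contributes its smoothing line, minus a copy of $T_X$. A point over a branch
leg contributes minus its tangent line.

Suppose that $\sigma$ permutes cyclically $j$ lines with first Chern class
$u$, and that $\sigma^j$ acts on them by $\zeta\ne1$. Then their class
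$\Td_\sigma$ is $1/(1-\zeta^{-1}e^{-ju})$. If $\zeta^e=1$, then
$|1-\zeta|\ge4/e$, and so
\begin{equation}
\label{eq.small}
\Big|\frac{1-\zeta^{-1}\exp(z)}{1-\zeta^{-1}}-1\Big|\le\frac12
\qquad\text{for }|z|\le\frac1e .
\end{equation}

Consider an edge from $v$ to $w$ that is an orbit of $j$ nodes. Its branches
have stabilizers of orders $e_+=k_v/j$ and $e_-=k_w/j$. In terms of the $\psi$
classes of the quotients, $-u=\psi_+/e_++\psi_-/e_-$. We apply
\eqref{eq.small} with $e=e_+e_-$, and then Cauchy's inequality. The norm
\eqref{eq.norm} of the smoothing factor is at most
$$
e_+e_-\sum_{a,b}\binom{a+b}{a}\frac{k_w^a\,k_v^b}{a!\,b!}
\le k_vk_w\exp(2k_v+2k_w).
$$
The factorials in \eqref{eq.norm} are essential here, because the powers of
$\psi_+$ come with the order $k_w$ of the \emph{other} vertex. The copies of
$T_X$ contribute $\prod_t(1-\exp(-jt))/t$, where $t$ runs over the Chern roots
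of $T_X$. This has norm at most $Cj^{2x}$.

A folded leg is estimated in the same way, with $-u=2\psi_+/e_+$ and
$\zeta^{e_+}=1$. Its copies of $T_X$ contribute $\prod_t(1+\exp(-jt))$. A
branch leg contributes $1-\zeta^{-1}\exp(j\psi_+/e_+)$. We conclude that
\emph{the edges and unnumbered legs contribute series in the $\psi$ classes,
with coefficients in $H^*(X;\BC)$, whose norms have product at most
$\prod_vC^{k_vn_v}$}. The K\"unneth decomposition of $\Delta$ costs a further
factor $C$ for each edge.

\subsection{The weights of vertices}

We drop the index $v$ from the weights of a vertex.

\begin{lemma}
\label{lem.vertex}
For all $\phi_i\in H^*(X;\BC)[[z]]$ we have
$$
\Big|\int_{[M^\tau]^{\vir}}\Td_\sigma(T_v)\prod_i\ev_i^*\phi_i(\psi_i)\Big|
\le C^{kN}(2g)!\,n!\prod_i|\phi_i| .
$$
\end{lemma}

\begin{proof}
Let $T_\zeta$, for $\zeta^k=1$, be the eigenparts of the first term of $T_v$.
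They contribute $\sum_{\zeta,i}s_{\zeta,i}\ch_i(T_\zeta)$ to $\log\Td_\sigma$,
where $\sum_is_{\zeta,i}u^i/i!$ is the logarithm of \eqref{eq.td}. By
\eqref{eq.small}, $|s_{\zeta,i}|\le i!\,k^i$ for $i\ge1$.

The ranks of the $T_\zeta$ are at most $CN$ in absolute value. Since
$\prod_{\zeta\ne1}|1-\zeta|=k$ and $|1-\zeta|\le2$, we have
$\sum_{\zeta\ne1}|\log|1-\zeta||\le2k\log2$. So the constant term of
$\Td_\sigma(T_v)$ is at most $C^{kN}$.

An orbit of $j$ balanced nodes contributes $j\delta/(1-e^{-j\delta})$. Here
$j\delta$ is $\lambda$ times the boundary divisor of the quotient curve. We
have $\lambda=k$ if a component was inserted, and $\lambda=j^2/k\le k$
otherwise.

Together with \eqref{eq.rr}, this shows that the part of
$\log\Td_\sigma(T_v)$ of positive degree has the form
$$
\pi_*\Theta+\sum_i\Theta_i(\psi_i)+\tfrac12\iota_*\Theta'(\psi_+,\psi_-).
$$
Here $\Theta$ is a linear combination of the classes $A^af^*\ch_b(T_X)$, and
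$\Theta_i,\Theta'$ have coefficients in $H^*(X;\BC)$. The series $\Theta'$
depends on the type of the node and on its monodromy. The terms of total
degree $i$ have coefficients of size at most $i!\,(Ck^2)^i$. Their degree in
$A$, or in the $\psi$ classes, is at least $i-x-1$.

We may assume that each $\phi_i$ is a homogeneous monomial. Then only one
degree of $\Td_\sigma(T_v)$ contributes to the integral, and it is at most
$CN$. Multiply the terms of degree $i$ by $(C'k^2)^{-i}$, for a large constant
$C'$. This changes the integral by a factor of at most
$(C'k^2)^{CN}\le C^{kN}$. Since $A\prec A+4\ell$, we can thus arrange that
\begin{itemize}
\item $|\Theta_i|\le1$ and $|\Theta'|\le1$;
\item the real and imaginary parts of $\exp(\pi_*\Theta)$ are majorized by
$\cK$, on every space of stable maps to $X$.
\end{itemize}

By the excess intersection formula,
$$
\exp\big(\tfrac12\iota_*\Theta'\big)=\sum_{\Gamma'}\frac1{|\Aut\Gamma'|}\,
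\iota_{\Gamma'*}\prod_{\text{edges}}
\frac{1-\exp(-(\psi_++\psi_-)\Theta')}{\psi_++\psi_-}.
$$
The sum is over the dual graphs of stable maps. These are weighted graphs of
genus $g$ and size $N$, with all orders equal to $1$. Each edge factor has
norm at most $e^2$. The class $\exp(\pi_*\Theta)$ restricts to the product of
the same classes over the vertices.

Over the stratum of $\Gamma'$, the space $M^\tau$ splits according to the
monodromies at the edges. The pieces are flat over the stratum, and their
degrees add up to at most $k^{2g+2n}$. By the splitting axiom \cite{Be}, the
virtual class of the stratum is the product of those of its vertices, cut by
the diagonals. Apply Proposition \ref{prop.vir} and Lemma \ref{lem.major}(e)
at each vertex $w$ of $\Gamma'$. The rescaled integral is at most
$$
C^{kN}\prod_i|\phi_i|\ \sum_{\Gamma'}\frac1{|\Aut\Gamma'|}\prod_w(2g_w)!\,n_w! ,
$$
and Lemma \ref{lem.graphs} finishes the proof.
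\end{proof}

\subsection{Proof of Proposition \ref{prop.inertia}}

Suppose that the $i$th leg is attached to $v$. Its point is fixed by $\sigma$,
so $m_i=k_v$, and $m_i\psi_i$ is the $\psi$ class of the quotient. Insert
\eqref{eq.glue} into $J_{\zeta,b}$ and decompose the diagonals. A term
vanishes unless $b_i$ is at most the virtual dimension of $M^{\tau_v}$, which
is at most $CN_v$. With \eqref{eq.size}, this gives the first claim.

By Section \ref{sub.edges} and Lemma \ref{lem.vertex}, the sum in the second
claim is at most
$$
\prod_i\frac{\|\gamma_i\|}{b_i!}\ \sum_\Gamma\frac1{|\Aut\Gamma|}
\prod_vk_v^{2g_v+2n_v}\,C^{k_vN_v}(2g_v)!\,n_v! .
$$
Now use $k_v^{2g_v+2n_v}\le C^{k_vN_v}$, the inequality \eqref{eq.size}, and
Lemma \ref{lem.graphs}. \qed

\subsection{Proof of Theorems \ref{thm.bound} and \ref{thm.conv}}

Expand the exponentials in \eqref{eq.kaw}, and apply Proposition
\ref{prop.inertia} with $\gamma_i=\ch E_i$. Since
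$\sum_b|a|^b/b!^2\le e^{2\sqrt{|a|}}$, Theorem \ref{thm.bound} follows.

On the domain of Theorem \ref{thm.conv}, the term $(n,\beta)$ of $F_g$ is
therefore at most $C^{2g+n+3d}(2g)!\,\varepsilon^{n+d}$. The number of
effective classes of degree $d$ grows polynomially, so the sum converges for
small $\varepsilon$. Near the origin the quantum pairing is close to the Euler
pairing, hence invertible. So the structure constants of the quantum product
converge too. \qed

\section{Proof of Theorem \ref{thm.nice}}
\label{sec.nice}

For a root of unity $\zeta$, let $J_{\zeta,b}$ now denote the sum of the
integrals of Proposition \ref{prop.inertia} with $\zeta_1=\zeta$, $b_1=b$, all
other $b_i=0$, and $\gamma_i=\ch E_i$. Summing \eqref{eq.kaw} over $a_1$, we
get
\begin{equation}
\label{eq.poles}
R(q)=\sum_{\zeta,b}J_{\zeta,b}\,\frac{p_b(\zeta q)}{(1-\zeta q)^{b+1}},
\qquad\text{where}\quad
\frac{p_b(q)}{(1-q)^{b+1}}=\sum_{a\ge0}\frac{a^b}{b!}\,q^a .
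\end{equation}
The normalized Eulerian polynomial $p_b$ has degree at most $b$. Its
coefficients are nonnegative and add up to $1$.

Let $\zeta$ have order $m$. If $J_{\zeta,b}\ne0$, then $m(b+1)\le cN$. So
$(q)_{cN}$ contains the factors $1-q^{jm}$ for $j=1,\dots,b+1$. Dividing such
a factor by $1-\zeta q$ leaves a polynomial of norm $jm$. Hence
$$
\Big\|\frac{(q)_{cN}}{(1-\zeta q)^{b+1}}\Big\|_1\le2^{cN}m^{b+1}(b+1)!
\le2^{cN}cN\cdot m^b\,b! .
$$
The factor $m^bb!$ is exactly the one that Proposition \ref{prop.inertia}
absorbs, and $b$ takes at most $cN$ values. So $f=(q)_{cN}R$ is a polynomial
with the stated degree and norm. Its coefficients are integers because
$R\in\BZ[[q]]$. \qed

\section{Proof of Theorem \ref{thm.fano}}
\label{sec.fano}

Let $X$ be Fano, $g=0$, $n=2$ and $\beta\ne0$. Let $\gamma,\gamma'$ be
homogeneous rational classes, and suppose that $\psi_1^a\,\ev^*(\gamma\times\gamma')$
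has degree equal to the virtual dimension $x-1+\nu$. Choose an integer
$w\ne0$ and a class $E\in K^0(X^2)$ with $\ch E=w\,\gamma\times\gamma'$. They
do not depend on $\beta$. The series
$$
R(q)=\sum_{j\ge0}q^j\,\chi\big(X^2,E\otimes\ev_*(\cO^{\vir}\otimes L_1^j)\big)
$$
has integer coefficients and an expansion \eqref{eq.poles}.

The graphs in \eqref{eq.glue} are now trees, which we root at the vertex $v_0$
that carries the first leg. There are no folded legs, because $\sigma$ fixes a
marked point. A general cover in $\tau_v$ is a union of copies of $\BP^1$. So
either no flag at $v$ has a nontrivial stabilizer, or exactly two do. In the
second case, one of the two leads to the first marked point. Hence every
vertex has at most one branch leg.

\subsection{The pole at $q=1$}

This pole comes from the graphs with $k_{v_0}=1$. Let such a graph have $p$
vertices and $s$ branch legs, so that $s\le p-1$. Its term in \eqref{eq.glue}
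has dimension
$$
\sum_v\big(x-3+n_v+c_1(X)\cdot\beta_v\big)-x(p-1)
=x-p+s+\sum_vc_1(X)\cdot\beta_v .
$$
We have $\nu=\sum k_v\,c_1(X)\cdot\beta_v$. In genus $0$, a nontrivial
automorphism is nontrivial on some component that is not contracted. So the
dimension is less than $x-1+\nu$ unless $\sigma=1$. Therefore $J_{1,b}=0$ for
$b>a$, and
\begin{equation}
\label{eq.lead}
\lim_{q\to1}(1-q)^{a+1}R(q)=J_{1,a}=w\,\la\tau_a\gamma,\gamma'\ra_{0,\beta}.
\end{equation}

\subsection{The other poles}

A pole at a root of unity of order $m>1$ comes from the graphs with
$k_{v_0}=m$. All but two flags at $v_0$ are then edges with trivial
stabilizer. Beyond each of them lie $m$ disjoint trees of curves without
marked points, and each tree has positive degree. Put
$e=c_1(X)\cdot\beta_{v_0}+n_{v_0}-2$. Then $me\le\nu$, and $e\ge1$ by
stability.

The virtual dimension at $v_0$ is $x-1+e$. So $m\le\nu$, and the pole has
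order at most $x+\lfloor\nu/m\rfloor$. If $\gamma=\mathrm{pt}$, its order is
at most $\lfloor\nu/m\rfloor$.

\subsection{Conclusion}

Let $\Phi_m$ be the $m$th cyclotomic polynomial. We have shown that
$$
(1-q)^{a+1}R(q)\prod_{m=2}^\nu\Phi_m(q)^{x+\lfloor\nu/m\rfloor}\in\BZ[q].
$$
For $m\ge2$, $\Phi_m(1)$ equals $p$ if $m$ is a power of the prime $p$, and
equals $1$ otherwise. Setting $q=1$ and using \eqref{eq.lead}, we find
\begin{equation}
\label{eq.int}
w\,\nu!\,\operatorname{lcm}(1,\dots,\nu)^x\,
\la\tau_a\gamma,\gamma'\ra_{0,\beta}\in\BZ .
\end{equation}
For $\gamma=\mathrm{pt}$ and $\gamma'=1$ we can take $w=1$ and omit the least
common multiple. The string equation then gives part (a).

For part (b) we may assume that $\gamma$ and $\gamma'$ are homogeneous. Write
the series as $\sum c_\nu t^\nu/\nu!$. By \eqref{eq.int}, the common
denominators grow at most exponentially. Since $a\ge\nu-x-1$ and $N\le C\nu$,
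Proposition \ref{prop.vir} shows that $|c_\nu|$ does too.

Finally, add to these series the Poincar\'e pairings of $\gamma$ and
$\gamma'$. By the divisor equation and the topological recursion relation, the
results are the entries of a matrix $S$ that satisfies
$$
t\,\frac{dS}{dt}=(c_1(X)\star_t)\,S-S\,(c_1(X)\cup),
$$
where $\star_t$ is the small quantum product. This system has polynomial
coefficients, because $X$ is Fano. \qed

\end{document}
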